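\documentclass[11pt,a4paper]{article}
\usepackage{amsthm,amsmath,amssymb,enumerate}

\title{\textsc{Aperiodicity and undecidability of multiple tilings by a convex body}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\chf}{\mathbf{1}}
\newcommand{\setcond}[2]{\left\{#1 \, : \, #2 \right\}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\lin}{\operatorname{lin}}
\newcommand{\sgn}{\operatorname{sgn}}

\newtheorem{nn}{}
\newtheorem{theorem}[nn]{Theorem}
\newtheorem{lemma}[nn]{Lemma}
\newtheorem{corollary}[nn]{Corollary}

\begin{document}

\maketitle

\begin{abstract}
By the theorem of Venkov and McMullen, a convex body that tiles $\R^d$ by translations also tiles along a lattice, and one can recognize such a body by inspecting its faces. We show that neither property survives the passage to $m$-fold tilings. In every dimension $d \ge 34$ there is a zonotope with integer vertices that, for some $m$, admits $m$-fold translative tilings, none of which is periodic or even a finite union of periodic families. Moreover, in every fixed dimension $d \ge 34$, no algorithm decides whether a given zonotope with integer vertices admits a translative tiling of a given multiplicity.
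\end{abstract}

\section{Introduction}

Let $d, m \in \N$, let $K \subseteq \R^d$ be a convex body and let $T$ be a discrete multiset in $\R^d$. We write $K+T$ for the family of the translates $K+t$ with $t \in T$. This family is an \emph{$m$-fold translative tiling}, or a tiling of \emph{multiplicity} $m$, if almost every point of $\R^d$ lies in exactly $m$ of its members. The multiset $T$ and the tiling are called \emph{quasi-periodic} if $T$ is a finite union, counted with multiplicities, of translated lattices of rank $d$. They are \emph{periodic} if these lattices can be taken to coincide. A \emph{lattice zonotope} is a $d$-dimensional Minkowski sum of finitely many segments with endpoints in $\Z^d$.

Which convex bodies admit an $m$-fold translative tiling, and can the tiling be chosen periodic? For $m=1$, both questions were answered by Venkov \cite{Ven54} and McMullen \cite{McM80}. A convex body tiles by translations if and only if it is a centrally symmetric polytope with centrally symmetric facets whose belts have four or six facets, and in this case it tiles along a lattice.

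For general $m$, there is a series of results pointing in the same direction. The tile is still a centrally symmetric polytope with centrally symmetric facets, as shown by Gravin, Robins and Shiryaev \cite{GRS12}. Multiple tiles with respect to a given lattice were characterized by Bolle \cite{Bol94} in the plane and by Lev and Liu \cite{LL19} in all dimensions. Kolountzakis \cite{Kol00} proved that all multiple tilings by a convex polygon other than a parallelogram are quasi-periodic, and Liu \cite{Liu} proved that they are periodic. Gravin, Kolountzakis, Robins and Shiryaev \cite{GKRS13} obtained quasi-periodicity in $\R^3$, except for zonotopes whose generators lie in two planes. Tiles of small multiplicity have been classified in dimensions two and three; see \cite{Zon18,HSYZ}. In arbitrary dimension, Averkov \cite{Ave18} described the $m$-fold lattice tilings that arise in the equality case of van der Corput's inequality, and pointed to the difficulty of characterizing $m$-fold tilings in general.

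Without convexity the picture is different. Greenfeld and Tao \cite{GT24,GT23} showed that a single translational tile can be aperiodic and that tileability is undecidable. Both phenomena have recently been found in dimension three \cite{OAI26,DL26}. By the theorem of Venkov and McMullen, the tiles in these results cannot be convex. Our main result says that convexity is no obstacle once the multiplicity may exceed one.

\begin{theorem}
\label{thm:main}
Let $d \ge 34$.
\begin{enumerate}[(a)]
\item \label{main:aper} There exist a lattice zonotope $P \subseteq \R^d$ and $m \in \N$ such that $P+T$ is an $m$-fold tiling for some set $T \subseteq \Z^d$, but for no quasi-periodic multiset $T$ in $\R^d$.
\item \label{main:undec} No algorithm decides, given a lattice zonotope $P \subseteq \R^d$ and $m \in \N$, whether $P$ admits an $m$-fold translative tiling.
\end{enumerate}
\end{theorem}

Thus $m$-fold translative tiles have no effective characterization, even for rational zonotopes of a fixed dimension. Convex bodies having \emph{some} multiple tiling that is not quasi-periodic were known from \cite{GKRS13}. Those tilings are modifications of periodic tilings of the same multiplicity, whereas in \eqref{main:aper} the aperiodicity is forced.

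Every lattice zonotope $P$ tiles along $\Z^d$ with multiplicity $\vol(P)$. So our examples do not answer the question from \cite{GRS12} whether a multiple translative tile is a multiple lattice tile of some possibly different multiplicity. For the same reason, the least multiplicity $\tau(P)$ of a translative tiling by a lattice zonotope $P$ is finite. The construction has the following consequence.

\begin{corollary}
\label{cor:tau}
For every $d \ge 34$, the function $\tau$ is not computable on lattice zonotopes in $\R^d$, and there is a lattice zonotope $P \subseteq \R^d$ for which no tiling of multiplicity $\tau(P)$ is quasi-periodic.
\end{corollary}

We do not claim that the bound $34$ is optimal, and our multiplicities are very large. It remains open whether aperiodicity can be forced with $m=2$.

The main new tool is Theorem~\ref{thm:transfer}, which turns a system of linear conditions on a subset of $\Z^n$ into a zonotope. Such a zonotope cannot tile merely because all parallelepipeds spanned by its generators do. Indeed, the density of $T$ would then be an integer multiple of the density of the lattice spanned by the generators, and copies of that lattice would give a periodic tiling. We get around this by using hexagonal summands that tile along a lattice much sparser than the one spanned by their edges. To exclude unwanted tilings, we use signed measures on parallel faces, a method due to Kolountzakis \cite{Kol00} and developed in \cite{GKRS13,LL19}.

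The combinatorial part follows the strategy of Greenfeld and Tao. The use of graphs of functions with values in a finite group, of $p$-adic labels, and of Wang tiles placed according to valuations comes from \cite{GT24,GT23}. Pointwise constraints on three one-periodic functions are discussed in \cite{Gre25}. We need a version of bounded size that remains rigid under real translations, and so we give it with full proofs.

Section~\ref{sec:prelim} collects notation and the Fourier-analytic tools. Section~\ref{sec:zono} constructs the zonotopes, and Section~\ref{sec:wang} constructs the conditions to which they are applied. The two parts are combined in Section~\ref{sec:proofs}.

\section{Preliminaries}
\label{sec:prelim}

We write $\N=\{1,2,\ldots\}$ and $\Z^\ast:=\Z \setminus \{0\}$. The cyclic group of order $p$ is $\Z/p$, while $\Z_2$ is the ring of $2$-adic integers. The origin is $o$, the standard basis is $e_1,\ldots,e_d$, the linear hull is $\lin$, and $\chf_X$ is the characteristic function of $X$.

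A \emph{Wang tile} is a unit square with colored edges. A finite set $W$ of Wang tiles \emph{tiles the plane} if translates of its elements can be placed on $\Z^2$ with matching colors on common edges. By compactness, it is enough to tile a quadrant. Berger \cite{Ber66} proved that no algorithm decides whether a given $W$ tiles the plane.

For a discrete multiset $T$, let $\delta_T:=\sum_{t \in T} \delta_t$. Constants are identified with multiples of the Lebesgue measure. Then $K+T$ is a tiling of multiplicity $\rho \vol(K)$ if and only if $\chf_K \ast (\delta_T - \rho)=0$. In this case $\delta_T$ is \emph{translation bounded}, that is, its total variation on unit cubes is uniformly bounded. The \emph{spectrum} $\spec(\mu)$ of a translation bounded complex measure $\mu$ is the support of its distributional Fourier transform $\widehat{\mu}$, taken with the kernel $\exp(-2\pi \mathrm{i}\, \xi \cdot x)$.

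For a vector $v$, let $\lambda_v$ be the uniform probability measure on $[o,v]$ and let $\Delta_v:=\delta_o - \delta_v$. One has
\[
\widehat{\lambda_v}(\xi)=0 \iff \xi \cdot v \in \Z^\ast,
\qquad
\widehat{\Delta_v}(\xi)=0 \iff \xi \cdot v \in \Z.
\]

\begin{lemma}
\label{lem:spec}
Let $\mu$ be translation bounded and let $\sigma$ be a compactly supported complex measure. If $\sigma \ast \mu=0$, then $\widehat{\sigma}$ vanishes on $\spec(\mu)$. The converse holds if $\sigma$ is a convolution of measures of the form $\lambda_v$ and $\Delta_v$.
\end{lemma}
\begin{proof}
The first assertion follows from $\widehat{\sigma} \widehat{\mu}=0$. For the converse, it suffices to show $\sigma \ast f=0$ for $f=\psi \ast \mu$, where $\widehat{\psi}$ is smooth and compactly supported. The function $f$ is smooth and bounded, and the distribution $\widehat{f}$ has compact support and some finite order $k$. All derivatives of $\widehat{\sigma}^{\,k+1}$ up to order $k$ vanish on this support. Hence $\widehat{\sigma}^{\,k+1} \widehat{f}=0$ by \cite[Thm.~2.3.3]{Hor}, and a convolution power of $\sigma$ annihilates $f$.

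It remains to remove repeated factors. Let $f$ be any smooth bounded function. If $\Delta_v \ast \Delta_v \ast f=0$, then $f(x+jv)$ is affine in $j \in \Z$, and so $\Delta_v \ast f=0$. If $\lambda_v \ast \lambda_v \ast f=0$, then differentiating twice in direction $v$ gives $\Delta_v \ast \Delta_v \ast f=0$. Thus $f$ has period $v$, and $\lambda_v \ast f = \lambda_v \ast \lambda_v \ast f=0$.
\end{proof}

For $n \le d$ we regard $\R^n$ as $\lin(e_1,\ldots,e_n) \subseteq \R^d$. A \emph{slice} of $T$ in $\R^n$ is the multiset obtained by projecting the points of $T$ in $\R^n \times (c+[0,1)^{d-n})$ to $\R^n$, where $c \in \R^{d-n}$. For a compactly supported measure $\sigma$ on $\R^n$, Fubini's theorem gives
\begin{equation}
\label{eq:slice}
\sigma \ast \lambda_{e_{n+1}} \ast \cdots \ast \lambda_{e_d} \ast (\delta_T-\rho)=0
\quad \Longrightarrow \quad
\sigma \ast (\delta_X - \rho)=0
\end{equation}
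for almost every slice $X$, that is, for almost every $c$.

Now let $P$ be a $d$-dimensional sum of segments $[o,v]$, where $v$ runs through a finite set of non-zero \emph{generators}. A \emph{flat} is a linear subspace spanned by generators. For a flat $V$, let $\mu_V$ be the $\dim(V)$-dimensional Lebesgue measure on the sum of the segments $[o,v]$ contained in $V$. If $V' \subseteq V$ is a flat of codimension one in $V$, cut out by a linear function $\ell$, then this sum has two facets parallel to $V'$. They differ by the translation
\[
t(V,V') := \sum_{\text{generators } v \in V} \sgn(\ell(v))\, v,
\]
which is defined up to sign.

Fix $\xi \in \R^d$. We call a flat $V$ \emph{active} for $\xi$ if there is a chain of flats $V_0 \subseteq \cdots \subseteq V_j=V$ with $j \ge 0$, each of codimension one in the next, such that $\widehat{\mu_{V_0}}(\xi) \ne 0$ and $\xi \cdot t(V_i,V_{i-1}) \notin \Z$ for $1 \le i \le j$. We shall only use the following rules.
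\begin{enumerate}
\item[(A1)] A flat orthogonal to $\xi$ is active.
\item[(A2)] A line containing exactly one generator $v$ is active if $\xi \cdot v \notin \Z^\ast$.
\item[(A3)] If $V'$ is active and $\xi \cdot t(V,V') \notin \Z$, then $V$ is active.
\item[(A4)] A direct sum $V \oplus V'$ of active flats is active if each of its generators lies in $V$ or in $V'$.
\end{enumerate}
The first three are immediate. For (A4), start with $V_0 \oplus V_0'$, whose measure is a positive multiple of $\mu_{V_0} \ast \mu_{V_0'}$, and perform the steps of the two chains one after the other.

\begin{lemma}[cf.\ \cite{Kol00,GKRS13,LL19}]
\label{lem:flag}
Let $P+T$ be a tiling of multiplicity $\rho \vol(P)$. If $\R^d$ is active for $\xi$, then $\xi \notin \spec(\delta_T-\rho)$.
\end{lemma}
\begin{proof}
Let $\nu$ be a signed measure with locally finite support, and let $V' \subseteq V$ be as above. On each translate of $V$, the measure $\mu_V \ast \nu$ has a piecewise constant density. At a generic point of a translate of $V'$, only facets parallel to $V'$ can make this density jump. Up to sign and translation, the jump is the density of $\mu_{V'} \ast \Delta_{t(V,V')} \ast \nu$. So the latter measure vanishes whenever the density of $\mu_V \ast \nu$ is constant.

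Take a chain showing that $\R^d$ is active and put $t_i:=t(V_i,V_{i-1})$. Descending along the chain, we obtain $\mu_{V_0} \ast \Delta_{t_1} \ast \cdots \ast \Delta_{t_j} \ast (\delta_T - \rho)=0$. Now apply Lemma~\ref{lem:spec}.
\end{proof}

\section{Zonotopes with prescribed tiling conditions}
\label{sec:zono}

A \emph{block} in $\Z^n$ is a non-empty finite set $G=-G \subseteq \Z^n \setminus \{o\}$ together with \emph{lengths} $r(g)=r(-g) \in \N$, for $g \in G$, that are either all even or all odd. The block \emph{annihilates} a function $f:\Z^n \to \mathbb{C}$ if
\[
\sum_{j=0}^{r(g)-1} f(x+jg)=0 \qquad \text{for all } x \in \Z^n \text{ and } g \in G.
\]
In this case every vector $r(g)g$ is a period of $f$. We also define
\[
\cN(G):=\setcond{\eta \in \R^n}{r(g)\, \eta \cdot g \in \Z^\ast \text{ for all } g \in G}.
\]

\begin{theorem}[From blocks to zonotopes]
\label{thm:transfer}
Let $n \ge 2$ be even. From blocks $G_1,\ldots,G_s$ in $\Z^n$ one can compute a lattice zonotope $P \subseteq \R^{d}$, where $d=n+2s$, such that the following hold for every $\rho>0$:
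\begin{enumerate}[(a)]
\item \label{tr:suff} Suppose that, for some $X \subseteq \Z^n$, the function $\chf_X-\rho$ on $\Z^n$ is a finite sum of functions each annihilated by one of the blocks. Then $P+T$ is a tiling of multiplicity $\rho \vol(P)$ for some set $T \subseteq \Z^d$.
\item \label{tr:nec} Suppose that $P+T$ is a tiling of multiplicity $\rho \vol(P)$ for a multiset $T$ in $\R^d$. Then almost every slice $X$ of $T$ in $\R^n$ satisfies
\begin{equation}
\label{eq:spec}
\spec(\delta_X-\rho) \subseteq (\Z^n \setminus \{o\}) \cup \cN(G_1) \cup \cdots \cup \cN(G_s).
\end{equation}
\end{enumerate}
\end{theorem}

We start with the generators contributed by the blocks. Put $A:=\R^n$ and write $\R^d=A \oplus E_1 \oplus \cdots \oplus E_s$, where each plane $E_B$ is spanned by two standard basis vectors $y_B,z_B$. We omit the index $B$ when dealing with a single block.

Let $h$ be five times the least common multiple of the lengths of $G$. Thus $h \ge 5$, and $h$ has the parity of the lengths. For each pair $\pm g$ in $G$ we add $h-4$ new pairs of the form $\pm(1+jh)g$, with length $r(g)$, taking all added vectors distinct. This does not change which functions are annihilated, and it does not enlarge $\cN(G)$. So we may assume that
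\[
M:=\sum_{g \in G} r(g) \quad \text{is divisible by } 2(h-3).
\]
Choose an even $\kappa \ge 2$ so large that $k:=1+\kappa h$ satisfies $kG \cap G=\emptyset$. The block contributes three \emph{short generators}
\[
u_1:=y+z, \qquad u_2:=(h-2)y+(h-1)z, \qquad u_3:=z
\]
and, for every $g \in G$, two \emph{long generators}
\[
v_g:=r(g)(y+g), \qquad v_g':=r(g)(y-hz+kg).
\]
The sum of the long generators is $M(2y-hz)$. For $w \in E$, let
\[
t_1(w):=w-u_2-u_3, \qquad t_2(w):=w+u_1-u_3, \qquad t_3(w):=w+u_1+u_2.
\]
The short generators span a hexagon $Q$, whose opposite edges differ by the vectors $t_i(o)$. These vectors generate the lattice $\Lambda:=\Z y+\Z hz$, so $Q+\Lambda$ is a one-fold tiling of $E$.

\begin{lemma}
\label{lem:hex}
Let $w \in 2(h-3)(\Z y+\Z z)$. Assume that $\xi \cdot z \notin \Z^\ast$ and that $\xi \cdot y$ and $h\, \xi \cdot z$ are not both integers. Then $\xi \cdot u_i \notin \Z^\ast$ and $\xi \cdot t_i(w) \notin \Z$ for some $i \in \{1,2,3\}$.
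\end{lemma}
\begin{proof}
Let $\alpha_i,\omega \in \R/\Z$ be the classes of $\xi \cdot u_i$ and $\xi \cdot w$. Then $\alpha_2=(h-2)\alpha_1+\alpha_3$, and $\omega$ is $2(h-3)$ times an integer combination of $\alpha_1$ and $\alpha_3$. If the assertion fails, then
\[
\omega=-\alpha_1-\alpha_2, \qquad
\alpha_1 \ne 0 \Rightarrow \omega=\alpha_2+\alpha_3, \qquad
\alpha_2 \ne 0 \Rightarrow \omega=\alpha_3-\alpha_1.
\]
If $\alpha_1=0 \ne \alpha_2$, we get $\alpha_2=\alpha_3=\omega=-\alpha_2$. Thus $2\alpha_3=0$, which forces $\omega=0$, a contradiction. If $\alpha_2=0 \ne \alpha_1$, we get $\omega=\alpha_3=-\alpha_1$ and $(h-3)\alpha_1=0$. Again $\omega=0$, a contradiction. In the two remaining cases we get $\alpha_1=\alpha_3$ and $0=\alpha_1+\alpha_2=h\alpha_3$. Then $\xi \cdot y$ and $h\, \xi \cdot z$ are integers, which was excluded.
\end{proof}

For $g \in G$, let $U_g:=\lin(z,v_g)$ and $U_g':=\lin(v_g,v_g')$. Each of the planes $E$, $U_g$, $U_g'$ is a complement of $A$ in $A \oplus E$. Projecting the generators of the block to $A$ along these planes gives the following vectors, where $f \in G$:
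\begin{equation}
\label{eq:table}
\begin{array}{c|ccccc}
 & u_1 & u_2 & u_3 & v_f/r(f) & v_f'/r(f) \\ \hline
E & o & o & o & f & kf \\
U_g & -g & -(h-2)g & o & f-g & kf-g \\
U_g' & (\kappa-1)g & ((h-1)\kappa-h+2)g & \kappa g & f-g & k(f-g)
\end{array}
\end{equation}
In particular, $E$ contains only the short generators, while $U_g$ and $U_g'$ contain only the two generators that define them. Let $\cC \subseteq \Z^n$ be the set of all non-zero vectors occurring in \eqref{eq:table}, over all blocks and all $f,g$.

The remaining generators form a set $\cA \subseteq \Z^n$. We call linearly independent vectors $a_1,\ldots,a_n \in \cA$ a \emph{cluster} if the linear functions
\begin{equation}
\label{eq:ell}
\ell(x):=\det(a_1,\ldots,a_{n-2},a_{n-1},x), \qquad
\ell'(x):=\det(a_1,\ldots,a_{n-2},a_n,x)
\end{equation}
satisfy $\ell \ell'>0$ on $\cC$ and on all other elements of $\cA$. The cluster \emph{detects} $\eta \in \R^n$ if $\eta \cdot a_i \notin \Z$ for all $i$ and if, in the case $2\eta \notin \Z^n$, also $\eta \cdot (a_{n-1}+a_n) \notin \Z$.

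\begin{lemma}
\label{lem:cluster}
One can compute a finite set $\cA \subseteq \Z^n \setminus \{o\}$, whose sum lies in $2\Z^n$, such that every $\eta \in \R^n \setminus \Z^n$ is detected by a cluster.
\end{lemma}
\begin{proof}
We add clusters one at a time. Let $O$ be the open cone on which $\ell\ell'>0$ for all clusters added so far. It contains $\cC$, so it is non-empty. Given $\eta \notin \Z^n$, choose a standard basis vector $e$ with $\eta \cdot e \notin \Z$ and, if possible, $2 \eta \cdot e \notin \Z$. Choose integer vectors $c_1,\ldots,c_{n-1} \in O$ that span a hyperplane avoiding $e$, the set $\cC$ and the current set $\cA$. For $N \in \N$, put
\[
a_i:=Nc_i+\varepsilon_i e \quad (i<n), \qquad a_n:=a_{n-1}+\varepsilon_n e.
\]
For $i<n$, pick $\varepsilon_i \in \{0,1\}$ with $\eta \cdot a_i \notin \Z$. If $2\eta \in \Z^n$, let $\varepsilon_n:=2$. Otherwise, each of the conditions $\eta \cdot a_n \notin \Z$ and $\eta \cdot (a_{n-1}+a_n) \notin \Z$ excludes at most one $\varepsilon_n \in \{1,2,3\}$, so both can be met.

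As $N \to \infty$, both functions \eqref{eq:ell}, divided by $N^{n-1}$, converge to $\det(c_1,\ldots,c_{n-1},x)$. So for large $N$ we have $\ell(a_n)=\varepsilon_n \ell(e) \ne 0$, and the $a_i$ form a new cluster detecting $\eta$. They also lie in $O$, so the old clusters remain clusters.

We first treat the finitely many $\eta \in \{0,\frac12\}^n \setminus \{o\}$. After that, we treat an undetected $\eta \in [0,1)^n \setminus \{o\}$ as long as there is one. These points form a Boolean combination of finitely many rational hyperplane sections of $[0,1)^n$, so one can test whether there is one and find a rational one. Consider the $\eta \in \R^n/\Z^n$ such that, for every cluster, one of the numbers $\eta \cdot a_1,\ldots,\eta \cdot a_n,\eta \cdot (a_{n-1}+a_n)$ is an integer. They form the common zero set of some Laurent polynomials in the variables $\exp(2\pi \mathrm{i} \eta_j)$. This set shrinks strictly in every step of the second phase. By Hilbert's basis theorem, the process stops.

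Finally, the open cone $O$ contains infinitely many vectors of each class modulo $2\Z^n$. Adding a suitable one puts the sum into $2\Z^n$.
\end{proof}

Let $P$ be the zonotope generated by $\cA$ and by the short and long generators of all blocks. Note that $\cA$ spans $A$.

\begin{lemma}
\label{lem:active}
Let $\xi \in \R^d$ and let $\eta \in \R^n$ be its component in $A$. Assume that $\xi \cdot y_B \notin \Z^\ast$ and $\xi \cdot z_B \notin \Z^\ast$ for all $B$, and that $\eta$ does not belong to the right-hand side of \eqref{eq:spec}. Then $\R^d$ is active for $\xi$.
\end{lemma}
\begin{proof}
Call a block \emph{trivial} if $\xi \cdot y=\xi \cdot z=0$, and \emph{resonant} if
\[
\xi \cdot y=0, \qquad \xi \cdot z \notin \Z, \qquad h\, \xi \cdot z \in \Z.
\]
All other blocks are called \emph{ordinary}. They satisfy the assumptions of Lemma~\ref{lem:hex}.

\emph{Case 1: $\eta=o$.} Define $D_B \subseteq E_B$ to be $E$ for a trivial block, $\R y$ for a resonant block, and $\R u_i$ for an ordinary block, where $i$ is given by Lemma~\ref{lem:hex} with $w=M(2y-hz)$. The flat $A \oplus D_1 \oplus \cdots \oplus D_s$ is active by (A1), (A2) and (A4), since all its generators other than the chosen $u_i$ lie in a flat orthogonal to $\xi$ and complementary to these $u_i$.

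We enlarge the lines $D_B$ to the planes $E_B$ one at a time, using (A3). For an ordinary block, the vectors $y$ and $y-hz$ lie on the same side of $\R u_i$, and the translation vector of the step is $\pm t_i(w)$. Its scalar product with $\xi$ is not an integer. For a resonant block, the translation vector is $\pm(u_1+u_2+u_3-M(y-hz))$. Its scalar product with $\xi$ is $\pm(h+1+Mh)\, \xi \cdot z \notin \Z$. Thus $\R^d$ is active.

From now on, let $\eta \ne o$, so that $\eta \notin \Z^n$. For each resonant block, choose $g \in G$ with $r(g)\, \eta \cdot g \notin \Z^\ast$ and select the plane $U_g$. Since $\xi \cdot v_g=r(g)\, \eta \cdot g$, this plane is active by (A2) and (A4). For each other block, select the plane $E$. It is active by (A1), or by (A2), (A3) and Lemma~\ref{lem:hex} with $w=o$. The sum $U$ of the selected planes is a complement of $A$ in $\R^d$, and it is active by (A4).

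Take a cluster $a_1,\ldots,a_n$ detecting $\eta$ and extend $\ell$ and $\ell'$ linearly to $\R^d$ so that they vanish on $U$. By the definition of $\cC$, we have $\ell\ell'>0$ on all generators except the $a_i$ and those in $U$. Hence the hyperplanes $\ker \ell$ and $\ker \ell'$ are active flats, by (A2) and (A4). Let
\[
t:=\sum_v \sgn(\ell(v))\, v, \qquad t':=\sum_v \sgn(\ell'(v))\, v,
\]
where $v$ runs through all generators. By (A3), we are done if $\xi \cdot t$ or $\xi \cdot t'$ is not an integer.

\emph{Case 2: $2\eta \notin \Z^n$.} Since $\ell(a_n)=-\ell'(a_{n-1}) \ne 0$, we have $t-t'=\pm(a_{n-1}+a_n)$. So $\xi \cdot (t-t') \notin \Z$, as required.

\emph{Case 3: $2\eta \in \Z^n$ and $\eta \notin \Z^n$.} We compute $\xi \cdot t$ modulo $\Z$. Signs do not matter for terms in $\frac12 \Z$.
\begin{itemize}
\item The sum of $\cA$ lies in $2\Z^n$, and $a_1,\ldots,a_{n-1}$ are omitted. As $n$ is even, $\cA$ contributes $\frac12$.
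\item If the selected plane of a block is $E$, then by \eqref{eq:table} the generators $v_f,v_{-f}$ have opposite signs, and so do $v_f',v_{-f}'$. Their differences lie in $2\Z^n$. The block contributes $0$.
\item If the selected plane is $U_g$, then $u_1,u_2$ have the same sign and contribute $\pm h\, \xi \cdot z \in \Z$. The scalar products of $\xi$ with the long generators lie in $\frac12 \Z$, and they are congruent for $f$ and $-f$. Only $v_g$ is omitted. The block contributes $r(g)\, \eta \cdot g$.
\end{itemize}
If all resonant blocks contribute $0$, we are done. Otherwise $r(g)\, \eta \cdot g \in \frac12+\Z$ for some resonant block. Then $r(g)$ is odd, so $h$ is odd, and therefore $\xi \cdot z \notin \frac12 \Z$. For this one block, select $U_g'$ in place of $U_g$. As $k$ is odd, both $\xi \cdot v_g$ and $\xi \cdot v_g'$ lie in $\frac12+\Z$. So $U_g'$ is active, and so is the new hyperplane $\ker \ell$. By the last row of \eqref{eq:table}, the three short generators of this block now have the same sign. They contribute $\pm (h+1)\, \xi \cdot z$, while all other contributions add up to an element of $\frac12\Z$. Hence the new value of $\xi \cdot t$ is not an integer.
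\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
\eqref{tr:suff}: Fix an element $g_B$ of each block. Let $\theta:\Z^d \to \Z^n$ be the homomorphism that is the identity on $\Z^n$ and satisfies $\theta(y_B)=o$ and $\theta(z_B)=g_B$. Put $T:=\theta^{-1}(X)$. Since $P$ is centrally symmetric, we need to show that almost every translate of $P$ contains $\rho \vol(P)$ points of $T$. A lattice zonotope can be dissected into lattice parallelepipeds, so almost every translate of $P$ contains $\vol(P)$ points of $\Z^d$. It thus suffices to show the following: if $f$ is annihilated by $G=G_B$, then $f \circ \theta$ sums to zero over the lattice points in a generic translate of $P$.

Without the long generators of $G$, our zonotope is a product $Q \times P'$, where $P'$ lies in the coordinate subspace complementary to $E$. Adding a segment $[o,v]$ to a polytope attaches the prisms $F+[o,v]$ over the facets $F$ that face in direction $v$. Hence $P$ is dissected into $Q \times P'$ and prisms whose lateral edge is a long generator of $G$.

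The lattice points in a generic translate of a prism with lateral edge $v_g$ or $v_g'$ split into arithmetic progressions with $r(g)$ terms and difference $y+g$ or $y-hz+kg$. Under $\theta$, both differences are congruent to $g$ modulo the periods of $f$. So each progression contributes zero. The lattice points in a generic translate of $Q \times P'$ split into complete systems of representatives of cosets of $\Z y+\Z z$ modulo $\Lambda$. As $f \circ \theta$ is $\Lambda$-periodic, each system contributes a sum of the form $\sum_{j=0}^{h-1} f(x+jg_B)$, which is zero.

\eqref{tr:nec}: Choose any element $g_B$ from each block. Let $\sigma$ be the convolution of the $s$ measures $\lambda_{r(g_B)g_B}$ with one further factor, which is either $\lambda_{e_1} \ast \cdots \ast \lambda_{e_n}$ or $\Delta_{e_j}$ for some $j \le n$. Then $\widehat{\sigma}$ vanishes on the right-hand side of \eqref{eq:spec}. By Lemmas~\ref{lem:flag} and \ref{lem:active}, the Fourier transform of $\sigma \ast \lambda_{e_{n+1}} \ast \cdots \ast \lambda_{e_d}$ vanishes on $\spec(\delta_T-\rho)$. By Lemma~\ref{lem:spec} and \eqref{eq:slice}, almost every slice $X$ satisfies $\sigma \ast (\delta_X-\rho)=0$ for all of the finitely many choices of $\sigma$. The common zero set of the functions $\widehat{\sigma}$ is exactly the right-hand side of \eqref{eq:spec}. Another application of Lemma~\ref{lem:spec} completes the proof.
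\end{proof}

\section{Tiling conditions that simulate Wang tiles}
\label{sec:wang}

The aim of this section is the following result.

\begin{theorem}[From Wang tiles to blocks]
\label{thm:blocks}
From a non-empty finite set $W$ of Wang tiles one can compute $q \in \N$ and thirteen blocks in $\Z^8$ such that the following hold:
\begin{enumerate}[(a)]
\item \label{bl:suff} If $W$ tiles the plane, then there is a set $X \subseteq \Z^8$ such that $\chf_X-\frac{1}{4q}$ is a finite sum of functions each annihilated by one of the blocks.
\item \label{bl:nec} Let $\rho>0$, and let $X$ be a multiset in $\R^8$ such that $\delta_X$ is translation bounded and satisfies \eqref{eq:spec}. Then $\rho \ge \frac{1}{4q}$. In the case of equality, $W$ tiles the plane and $X$ is not a slice of a quasi-periodic multiset.
\end{enumerate}
\end{theorem}

A \emph{residue class} modulo $N$ is a coset of $N\Z^2$ in $\Z^2$. We call a map $\sigma$ defined on $\Z^2$ \emph{tame} if there is an $N \in \N$ such that $\sigma$ takes a common value on any two residue classes contained in the same residue class modulo $N$.

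\begin{lemma}
\label{lem:tame}
Let $X$ be a slice in $\R^8$ of a quasi-periodic multiset and let $D \subseteq \R^8$ be finite. Assume that, for $x \in \Z^2 \subseteq \R^8$, the value $\sigma(x)$ depends only on the multiplicities in $X$ of the points $x+z$ with $z \in D$. Then $\sigma$ is tame.
\end{lemma}
\begin{proof}
Let the multiset be the union of $t_j+\Lambda_j \subseteq \R^d$ for $1 \le j \le k$. The multiplicity of $x+z$ in $X$ is $\sum_j |(t_j+\Lambda_j) \cap (x+z+C)|$, for a fixed half-open cube $C$ of dimension $d-8$. Hence $\sigma=\Phi \circ \iota$, where $\iota:\Z^2 \to \prod_j \R^d/\Lambda_j$ is the natural homomorphism and the lift of $\Phi$ to $\R^{dk}$ is constant on each relatively open cell of a locally finite hyperplane arrangement.

The closure $H$ of $\iota(\Z^2)$ is a compact Lie group. Its identity component $H_0$ is a torus, possibly trivial, of some finite index $N$. For each multiple $N'$ of $N$, the set $\iota(N'\Z^2)$ is dense in $N'H=H_0$. So all residue classes contained in a given class modulo $N$ are mapped to dense subsets of the same coset of $H_0$. On some non-empty relatively open subset of this coset, $\Phi$ is constant.
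\end{proof}

Let $\Sigma$ be a finite set and let $R \subseteq \Sigma^3 \times \Z/2$. A \emph{solution} of $R$ consists of maps $\sigma_1,\sigma_2,\sigma_3:\Z^2 \to \Sigma$ and a constant $\varepsilon \in \Z/2$ such that
\[
\bigl(\sigma_1(x),\, \sigma_2(y),\, \sigma_3(-x-y),\, x_1+y_2+\varepsilon\bigr) \in R
\qquad \text{for all } x,y \in \Z^2.
\]

\begin{lemma}
\label{lem:adic}
From $W$ one can compute $\Sigma$ and $R$ with the following properties. If $W$ tiles the plane, then $R$ has a solution with $\varepsilon=0$. If $R$ has a solution, then $W$ tiles the plane. In no solution is $\sigma_1$ tame.
\end{lemma}
\begin{proof}
A \emph{label} is a triple $(c,l,u) \in \Z/4 \times \Z/3 \times \Z/8$ with $u$ odd. A non-zero $t=2^\nu u \in \Z_2$, with $u$ odd, has the label given by the residues of $(t,\nu,u)$. An element of $\Sigma$ consists of a first label, a second label and a tile from $W$. Three elements of $\Sigma$ thus give a first and a second triple of labels. Below, $(i,j,k)$ runs through the permutations of $(1,2,3)$. The relation $R$ is defined by four rules, of which the first two are imposed on each of the two triples.
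\begin{enumerate}
\item[(R1)] $c_1+c_2+c_3=0$. If $c_i$ is odd, then $l_i=0$ and $u_i \equiv c_i \pmod 4$.
\item[(R2)] Suppose $l_i=l_j$ and $u_i \equiv u_j \pmod 4$. Then either $l_k=l_i+1$ and $u_i+u_j+2u_k=0$, in which case we say that the triple has \emph{type} $k$, or $l_k=l_i$ and $u_k \equiv -u_i \pmod 4$.
\item[(R3)] If both triples have type $k$, then tiles $i$ and $j$ are equal. If the first triple has type $2$ and the second has type $3$, then tile $2$ fits to the right of tile $1$ and tile $3$ fits on top of tile $1$.
\item[(R4)] The entry in $\Z/2$ is the parity of the sum of $c_1$ from the first triple and $c_2$ from the second triple.
\end{enumerate}

The labels of non-zero $2$-adic integers with sum zero satisfy (R1). They also satisfy (R2): the first alternative holds if the valuations $\nu_i,\nu_j$ are equal, and the second holds otherwise. In particular, type $k$ implies $\nu_i=\nu_j=\nu_k-1$. Given a tiling by $W$, assign to $t \in (\Z_2 \setminus \{0\})^2$ the labels of its coordinates and the tile whose position is the pair of their valuations. Let $\sigma_1(x)=\sigma_2(x)$ be the symbol assigned to $x+(\frac23,\frac23)$ and let $\sigma_3(x)$ be the symbol assigned to $x-(\frac43,\frac43)$. This is a solution with $\varepsilon=0$.

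Now consider any solution. Call three maps into an abelian group \emph{balanced} if their values add up to zero whenever their arguments do. Balanced maps on three cosets of a subgroup $D$, whose sum is $D$, are affine with a common linear part. By (R1) and (R4), the maps $c_i$ of the first and of the second labels are affine, and their linear parts modulo $2$ are the first and the second coordinate, respectively.

Fix one of the two labels. For every $\nu \ge 0$ we construct balanced affine maps $\varphi_i:\Z^2 \to \Z/2^{\nu+2}$, lifting those of the previous stage, such that
\begin{equation}
\label{eq:stage}
\varphi_i(x)=2^\nu u \text{ with } u \text{ odd}
\quad \Longrightarrow \quad
l_i(x) \equiv \nu \ (\mathrm{mod}\ 3), \quad u_i(x) \equiv u \ (\mathrm{mod}\ 4).
\end{equation}
For $\nu=0$, take $\varphi_i=c_i$. Suppose stage $\nu$ has been reached. The linear part of the $\varphi_i$ is surjective. So $\Z^2$ has a basis $e,f$ such that the linear part sends $w:=2^\nu e$ to $2^\nu$ and has the kernel $D=\Z\, 4w+\Z f$. Choose points $z_1,z_2,z_3$ with sum $o$ and $\varphi_i(z_i)=0$, and put $F_i(t):=z_i+tw+D$ for $t \in \Z/4$.

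Every $x \in F_k(2)$ can be completed to a triple with sum $o$ by points of $F_i(1)$ and $F_j(1)$, and also by points of $F_i(-1)$ and $F_j(-1)$. By \eqref{eq:stage}, rule (R2) applies to both triples, and its second alternative cannot hold for both. Hence $l_k(x) \equiv \nu+1$, and all such triples have type $k$.

Lift the $\varphi_i$ to any balanced affine maps $\psi_i$ with values in $\Z/2^{\nu+3}$. Define maps $\delta_i$ with values in $\Z/2$ by the congruences modulo $8$
\[
u_i \equiv \psi_i/2^\nu+4\delta_i \quad \text{on } F_i(\pm 1),
\qquad
2u_i \equiv \psi_i/2^\nu+4\delta_i \quad \text{on } F_i(2).
\]
By (R2), the maps $\delta_i,\delta_j,\delta_k$ are balanced on $F_i(1),F_j(1),F_k(2)$ and on $F_i(-1),F_j(-1),F_k(2)$. So on all these cosets they are affine with one common linear part $\gamma:D \to \Z/2$. Adding the equations for the three triples $z_i+w$, $z_j+w$, $z_k-2w$, and doing the same with $-w$, we obtain
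\[
\sum_{k=1}^3 \delta_k(z_k-2w)=0=\sum_{k=1}^3 \delta_k(z_k+2w).
\]
Hence $\gamma(4w)=0$, and $\gamma$ extends to $\Z^2$ with $\gamma(e)=0$. The affine maps $\delta_k'(x):=\delta_k(z_k+2w)+\gamma(x-z_k)$ are balanced on $\Z^2$ and agree with $\delta_k$ on $F_k(2)$. So the maps $\psi_k+2^{\nu+2}\delta_k'$ satisfy \eqref{eq:stage} for $\nu+1$.

Passing to the limit for both labels, we get balanced affine maps $\Phi_i:\Z^2 \to \Z_2^2$. Their linear part is the identity modulo $2$, so their images are dense. Wherever a coordinate of $\Phi_i$ is non-zero, it determines $l_i$ and $u_i \bmod 4$ by \eqref{eq:stage}.

For $a,b \ge 0$, let $S_i(a,b)$ be the set of all $x$ with $\Phi_i(x) \in 2^a(1+4\Z_2) \times 2^b(1+4\Z_2)$. Points of $S_i(a,b)$ and $S_j(a,b)$, together with the negative of their sum, give two label triples of type $k$. By (R3), the tile of $\sigma_i(x)$ for $x \in S_i(a,b)$ therefore depends only on $(a,b)$. Choose $x,y$ with $\Phi_1(x)$ close to $(2^a,2^b)$ and $\Phi_2(y)$ close to $(-6 \cdot 2^a,5 \cdot 2^b)$. Then
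\[
x \in S_1(a,b), \qquad y \in S_2(a+1,b), \qquad -x-y \in S_3(a,b+1),
\]
and the label triples have types $2$ and $3$. By (R3), we have tiled a quadrant.

Finally, let $N \in \N$ have valuation $a$. There is a residue class modulo $N$ on which the first coordinate of $\Phi_1$ takes a dense set of values in $2^a\Z_2$. It contains two classes modulo $4N$ on which this coordinate has valuation $a$ and $a+1$, respectively. By \eqref{eq:stage}, $\sigma_1$ has no common value on these two classes. So $\sigma_1$ is not tame.
\end{proof}

We now translate $R$ into blocks. Choose distinct odd primes $p_1,p_2,p_3 \ge |\Sigma|$, and put $p_4=p_5:=2$ and $q:=p_1p_2p_3$. Pulling $R$ back along surjections $\Z/p_i \to \Sigma$, we may assume
\[
R \subseteq S:=\Z/p_1 \times \Z/p_2 \times \Z/p_3 \times \Z/2.
\]
The properties in Lemma~\ref{lem:adic} are preserved. Let
\[
V:=\Z/4 \times \prod_{i=1}^3 \Z/p_i, \qquad
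Y:=\prod_{i=1}^5 \Z/p_i, \qquad
\Gamma:=\Z^2 \times \Z^2 \times V \times Y.
\]
We write the elements of $\Gamma$ as $(x,y,v,b)$ with $v=(v_0,\ldots,v_3)$ and $b=(b_1,\ldots,b_5)$, and we put $x^{(1)}:=x$, $x^{(2)}:=y$, $x^{(3)}:=-x-y$. Let $\beta_1,\ldots,\beta_5$ be the standard generators of $Y$. Define a surjective homomorphism $\pi:\Z^8 \to \Gamma$ by sending $e_1,\ldots,e_4$ to the standard basis of $\Z^2 \times \Z^2$, sending $e_5$ to a generator of the cyclic group $V$, and setting
\[
\pi(e_6):=\beta_1+\beta_2+\beta_3+\beta_4, \qquad \pi(e_7):=\beta_5, \qquad \pi(e_8):=0.
\]
We use the following subgroups of $\Gamma$, the last two being given by equations in $\Z/4$:
\begin{gather*}
K_i:=\{x^{(i)}=o,\ v_i=0,\ b_i=0\} \qquad (i=1,2,3), \\
K_4:=\{v_0=2b_4\}, \qquad K_5:=\{v_0+x_1+y_2=2b_5\}.
\end{gather*}
For $s=(s_1,s_2,s_3,s_0) \in S$, let $\gamma_s \in V \times Y$ be the element with $v=(1,1,1,1)$ and $b=(s_1,s_2,s_3,s_0,0)$.

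For an index $i$, a subgroup $K \subseteq \Gamma$ and a set $J \subseteq V \times Y$, let $\Omega(i,K,J)$ be the set of the characters $\chi$ of $\Gamma$ that are trivial on $K$ and satisfy $\chi(\gamma) \ne 1$ for all $\gamma \in J \cup \{\beta_i\}$. We consider thirteen such sets:
\begin{equation}
\label{eq:thirteen}
\begin{array}{ll}
\text{I.} & \Omega(i,K_i,\emptyset) \quad (i=1,\ldots,5); \\[3pt]
\text{II.} & \Omega(1,\langle \beta_4,\beta_5 \rangle,\{\beta_2+\beta_3\}), \quad \Omega(2,\langle \beta_4,\beta_5 \rangle,\{\beta_3\}), \\[2pt]
 & \Omega(4,\langle \beta_5 \rangle,\{\beta_1+\beta_2+\beta_3\}), \quad \Omega(5,\langle \beta_4 \rangle,\{\beta_1+\beta_2+\beta_3\}), \\[2pt]
 & \Omega(4,\langle \beta_j \rangle,\{\beta_5\}) \quad (j=1,2,3); \\[3pt]
\text{III.} & \Omega\bigl(4,\{0\},\{\beta_1,\beta_2,\beta_3,\beta_5\} \cup \setcond{\gamma_s}{s \in S \setminus R}\bigr).
\end{array}
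\end{equation}
The \emph{support} of a character $\chi$ is $\setcond{i}{\chi(\beta_i) \ne 1}$. The characters in the $i$-th set of kind I have support $\{i\}$. The union of the seven sets of kind II consists of all characters whose support has two, three or four elements. The characters in the set of kind III have full support.

\begin{lemma}
\label{lem:char}
For each set $\Omega=\Omega(i,K,J)$ in \eqref{eq:thirteen} one can compute a block $G$ in $\Z^8$ such that the following hold:
\begin{enumerate}[(a)]
\item \label{ch:a} Let $\chi \in \Omega$, and let $F:\Gamma \to \mathbb{C}$ satisfy $F(\,\cdot\,+\gamma)=\chi(\gamma)F$ for all $\gamma \in K \cup J \cup Y$. Then $G$ annihilates $F \circ \pi$.
\item \label{ch:b} If $\eta \in \cN(G) \cap (0,1]^8$, then the character $z \mapsto \exp(2\pi \mathrm{i}\, \eta \cdot z)$ of $\Z^8$ equals $\chi \circ \pi$ for some $\chi \in \Omega$.
\item \label{ch:c} $G$ contains $e_6$ and $e_6+e_8$ with lengths dividing $2q$, or it contains $e_7$ and $e_7+e_8$ with length $2$.
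\end{enumerate}
\end{lemma}
\begin{proof}
Put $p:=p_i$. Choose $\beta \in \pi^{-1}(\beta_i)$ and a finite generating set $L$ of $\pi^{-1}(K)$ with $e_8 \in L$. Let $G_0$ consist of
\begin{itemize}
\item the vectors $j\beta$ and $\beta+jk$ with $1 \le j<p$ and $k \in L$,
\item one preimage of each element of $J$,
\item the vector $e_6$ if $i \le 4$, and the vector $e_7$ if $i=5$.
\end{itemize}
Let $G:=\setcond{\pm g+je_8}{g \in G_0,\ j \in \Z,\ |j| \le p\|g\|_1}$. For $g \in G$, the element $\pi(g)$ is non-zero and has finite order modulo $K$. Let $r(g)$ be the least common multiple of this order and $p$. If $p=2$, all lengths are even. Otherwise $K$ contains $\beta_4$ and $\beta_5$, and $\pi(G) \subseteq Y+K$, so all lengths are odd. Thus $G$ is a block, and \eqref{ch:c} holds. For $\chi \in \Omega$ and $g \in G$, the number $\chi(\pi(g))$ is an $r(g)$-th root of unity other than $1$; for $g=e_6$ this uses that $p_1,\ldots,p_4$ are distinct. This gives \eqref{ch:a}.

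Let $\eta$ be as in \eqref{ch:b}. The vectors $\beta$ and $\beta+k$ have length $p$, so $\eta \cdot \beta$ and all $\eta \cdot k$ with $k \in L$ lie in $\frac1p \Z$. In particular, $\eta_8=a/p$ with $1 \le a \le p$. If $a<p$, then $G$ contains the vector $a\beta-(p\, \eta \cdot \beta)e_8$, which is orthogonal to $\eta$. This contradicts $\eta \in \cN(G)$, and so $\eta_8=1$. If $\eta \cdot g \in \Z$ for some $g \in G_0$, then $G$ contains $g-(\eta \cdot g)e_8$, which gives the same contradiction. Hence $\eta \cdot g \notin \Z$ for all $g \in G_0$. Applied to $\beta+jk$ with $0 \le j<p$, this forces $\eta \cdot k \in \Z$ for all $k \in L$. Assertion \eqref{ch:b} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:blocks}]
We take the blocks from Lemma~\ref{lem:char}. Define $\phi:\Z/4 \to \Z/2$ by $\phi(0)=\phi(1)=0$ and $\phi(2)=\phi(3)=1$. One checks directly that
\begin{equation}
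\label{eq:carry}
\phi(v)+\phi(v+j)=jv+\phi(j) \qquad \text{for all } v,j \in \Z/4.
\end{equation}
The four shifts of $\phi$ are the only maps $\Z/4 \to \Z/2$ that change their value whenever the argument changes by $2$. If $X' \subseteq \Gamma$ is the graph of a map $a=(a_1,\ldots,a_5):\Z^2 \times \Z^2 \times V \to Y$, then
\begin{equation}
\label{eq:graph}
\chf_{X'}=\frac{1}{4q} \sum_{\psi} F_\psi,
\qquad
F_\psi(x,y,v,b):=\psi\bigl(b-a(x,y,v)\bigr),
\end{equation}
where $\psi$ runs through the characters of $Y$.

\eqref{bl:suff}: Take a solution of $R$ with $\varepsilon=0$ and define
\[
a_i:=\sigma_i(x^{(i)})\, v_i \quad (i \le 3), \qquad a_4:=\phi(v_0), \qquad a_5:=\phi(v_0+x_1+y_2).
\]
Let $X'$ be the graph of $a$ and let $X:=\pi^{-1}(X')$. The trivial character gives the constant $\frac{1}{4q}$ in \eqref{eq:graph}. We treat the other terms with Lemma~\ref{lem:char}\eqref{ch:a}, using that characters of subgroups of $\Gamma$ extend to $\Gamma$. If $\psi$ has support $\{i\}$, then $F_\psi$ is $K_i$-invariant, and the $i$-th block of kind I annihilates $F_\psi \circ \pi$. If the support has two, three or four elements, a block of kind II does so.

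Let $\psi$ have full support. Expand $F_\psi=\sum_\chi c_\chi(x,y)\chi(v,b)$, where $\chi$ runs through the characters of $V \times Y$ extending $\psi$. Suppose $c_\chi(x,y) \ne 0$, and let $s' \in R$ be the tuple given by the solution at $(x,y)$. By \eqref{eq:carry}, the function $F_\psi(x,y,\cdot,\cdot)$ is invariant under translation by $\gamma_{s'}$. Hence $\chi(\gamma_{s'})=1$. For $s \in S \setminus R$, the difference $\gamma_s-\gamma_{s'}$ is a non-zero element of the cyclic group $\langle \beta_1,\ldots,\beta_4 \rangle$, on which $\psi$ is injective. So $\chi(\gamma_s) \ne 1$, and the block of kind III annihilates $(c_\chi \chi) \circ \pi$.

\eqref{bl:nec}: We first show that $\rho \ge \frac{1}{4q}$, and that equality forces $X$ into a translate of $\Z^8$. Let $(g,g')$ be one of the pairs
\[
(e_6,e_7), \qquad (e_6+e_8,e_7), \qquad (e_6,e_7+e_8).
\]
Put $\omega:=\lambda_g \ast \lambda_{g'}$ and
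\[
\mu:=4q\, \lambda_{2qg} \ast \lambda_{2g'} \ast \delta_X
=\sum_{x \in X} \sum_{i=0}^{2q-1} \sum_{j=0}^{1} \omega \ast \delta_{x+ig+jg'}.
\]
By Lemma~\ref{lem:char}\eqref{ch:c}, the Fourier transform of $\lambda_{2qg} \ast \lambda_{2g'}$ vanishes on each of the thirteen sets $\cN(G)$. By \eqref{eq:spec} and Lemma~\ref{lem:spec}, the measure $\mu-4q\rho$ is annihilated by every $\Delta_{e_j}$ and by $\lambda_{e_1} \ast \cdots \ast \lambda_{e_8}$. So $\mu$ is $\Z^8$-periodic and has mass $4q\rho$ per unit cube. In particular, $X$ is non-empty, and after a translation we may assume $o \in X$.

Then $\mu \ge \omega \ast \delta_z$ for all $z \in \Z^8$. These measures are mutually singular, because $g$ and $g'$ belong to a basis of $\Z^8$. Hence $\mu \ge \omega \ast \delta_{\Z^8}$, which gives $4q\rho \ge 1$. Assume from now on that $4q\rho=1$. Then $\mu=\omega \ast \delta_{\Z^8}$, and so $X \subseteq \Z^8+\lin(g,g')$ for all three pairs. For $z \in X$, this says that $z_1,\ldots,z_5$, $z_8$, $z_8-z_6$ and $z_8-z_7$ are integers. Thus $X \subseteq \Z^8$. Moreover, the equality for the first pair shows that $X$ is a set and that
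\begin{equation}
\label{eq:partition}
\text{the sets } X+ie_6+je_7 \text{ with } 0 \le i<2q,\ 0 \le j<2 \text{ partition } \Z^8.
\end{equation}

Next we recover a solution of $R$. The set $\spec(\delta_X)$ is now $\Z^8$-periodic, so we may view it as a set of characters of $\Z^8$, represented by points of $(0,1]^8$. By \eqref{eq:spec} and Lemma~\ref{lem:char}\eqref{ch:b}, its non-trivial elements have the form $\chi \circ \pi$ with $\chi$ in one of the sets \eqref{eq:thirteen}. By Lemma~\ref{lem:spec}, $X$ is invariant under $\ker \pi$. Together with \eqref{eq:partition}, this shows that $X=\pi^{-1}(X')$ for the graph $X'$ of some map $a$.

For a character $\psi$ of a finite subgroup $H \subseteq \Gamma$, consider the function
\begin{equation}
\label{eq:component}
\sum_{\gamma \in H} \overline{\psi(\gamma)}\, \chf_{X'}(\,\cdot\,+\gamma),
\end{equation}
pulled back to a measure on $\Z^8$. It is a linear combination of translates of $\delta_X$, and translating its argument by $\gamma \in H$ multiplies it by $\psi(\gamma)$. So its spectrum contains only those $\chi \circ \pi \in \spec(\delta_X)$ for which $\chi$ extends $\psi$.

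For $H=Y$, the function \eqref{eq:component} is $F_\psi$. If $\psi$ has support $\{i\}$, then all these $\chi$ are trivial on $K_i$. By Lemma~\ref{lem:spec}, $F_\psi$ is $K_i$-invariant, and so is $b_i-a_i$. For $i \le 3$, this means that $a_i$ depends only on $x^{(i)}$ and $v_i$. For $i=4,5$, it means that $a_4=\phi(v_0+c)$ and $a_5=\phi(v_0+x_1+y_2+c')$ with constants $c,c'$. Let $\varepsilon$ be the parity of $c'-c$. By \eqref{eq:carry}, the function $a_4+a_5-(x_1+y_2+\varepsilon)v_0$ does not depend on $v$.

For $i \le 3$, put $\zeta_i:=\exp(2\pi \mathrm{i}/p_i)$. For $z \in \Z^2$, let $\sigma_i(z)$ be the least $s_i \in \{0,\ldots,p_i-1\}$ with
\[
\sum_{v_i \in \Z/p_i} \zeta_i^{\,a_i(z,v_i)-s_iv_i} \ne 0.
\]
It exists because a non-zero function has a non-zero Fourier coefficient. Given $x,y \in \Z^2$, put $s_i:=\sigma_i(x^{(i)})$ and $s_0:=x_1+y_2+\varepsilon$, and consider the character
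\[
\psi(v,b):=(-1)^{b_4+b_5-s_0v_0} \prod_{i=1}^3 \zeta_i^{\,b_i-s_iv_i}
\]
of $H=V \times Y$. The sum $\sum_{v \in V} \psi(v,a(x,y,v))$ factors into four non-zero sums. So \eqref{eq:component} does not vanish at $(x,y,0,0)$, and some character from \eqref{eq:thirteen} extends $\psi$. This character has full support, so it belongs to the set of kind III. Since $\psi(\gamma_s)=1$, we conclude that $s \in R$.

Thus $\sigma_1,\sigma_2,\sigma_3,\varepsilon$ is a solution of $R$. By Lemma~\ref{lem:adic}, $W$ tiles the plane and $\sigma_1$ is not tame. The value $\sigma_1(x)$ is determined by which points of $x+D$ belong to $X$, where $D$ is any finite set with $\pi(D)=V \times Y$. By Lemma~\ref{lem:tame}, $X$ is not a slice of a quasi-periodic multiset.
\end{proof}

\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:tau}}
\label{sec:proofs}

\begin{lemma}
\label{lem:reduction}
Let $d \ge 34$. From a non-empty finite set $W$ of Wang tiles one can compute a lattice zonotope $P \subseteq \R^d$ and a rational number $m>0$ such that the following hold:
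\begin{enumerate}[(a)]
\item \label{red:a} If $W$ tiles the plane, then $m \in \N$ and $P+T$ is an $m$-fold tiling for some set $T \subseteq \Z^d$.
\item \label{red:b} Every multiple tiling $P+T$ has multiplicity at least $m$. If its multiplicity is $m$, then $W$ tiles the plane and $T$ is not quasi-periodic.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:transfer} to the blocks from Theorem~\ref{thm:blocks}. This gives a lattice zonotope $P_0$ of dimension $8+2 \cdot 13=34$. Put
\[
P:=P_0 \times [0,1]^{d-34}, \qquad m:=\frac{\vol(P)}{4q}.
\]

\eqref{red:a}: By Theorems~\ref{thm:blocks}\eqref{bl:suff} and \ref{thm:transfer}\eqref{tr:suff}, there is an $m$-fold tiling $P_0+T_0$ with $T_0 \subseteq \Z^{34}$. Take $T:=T_0 \times \Z^{d-34}$.

\eqref{red:b}: Write the multiplicity of $P+T$ as $\rho \vol(P)$. By \eqref{eq:slice} with $\sigma=\chf_{P_0}$, some slice $T_0$ of $T$ in $\R^{34}$ gives a tiling $P_0+T_0$ of the same multiplicity. By Theorem~\ref{thm:transfer}\eqref{tr:nec}, some slice $X$ of $T_0$ in $\R^8$ satisfies \eqref{eq:spec}. The multiset $X$ is also a slice of $T$, and $\delta_X$ is translation bounded. The assertion now follows from Theorem~\ref{thm:blocks}\eqref{bl:nec}.
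\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For \eqref{main:aper}, apply Lemma~\ref{lem:reduction} to a single Wang tile whose four edges have the same color. For \eqref{main:undec}, note that by Lemma~\ref{lem:reduction} a set $W$ tiles the plane if and only if $m \in \N$ and $P$ admits an $m$-fold translative tiling. An algorithm for the latter question would contradict Berger's theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tau}]
By Lemma~\ref{lem:reduction}, the equality $\tau(P)=m$ holds if and only if $W$ tiles the plane. So $\tau$ is not computable. Whenever this equality holds, Lemma~\ref{lem:reduction}\eqref{red:b} shows that no tiling of multiplicity $\tau(P)$ is quasi-periodic.
\end{proof}

\end{document}
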